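\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Deep}{\mathscr D}
\newcommand{\Crit}{\mathscr C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\qs}{q_\star}
\newcommand{\Es}{E_\star}
\DeclareMathOperator{\Band}{Band}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Mixed spherical models at all temperatures]{Geometry of mixed spherical spin glasses at all temperatures -- beyond the perturbative regime}
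\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ben Arous, Subag and Zeitouni proved that the Gibbs measure of a mixed spherical spin glass is carried by thin bands around subexponentially many deep critical points on an inner sphere. They assumed a very low temperature and a second moment condition that forces one step of replica symmetry breaking. We prove this picture for every mixture other than the purely quadratic one, at every temperature, and on the sphere associated with any nonzero point in the support of the Parisi measure. No parity or genericity is assumed, and models with full replica symmetry breaking are included. On the outermost relevant sphere the bands are pure states, and the overlap of two samples, at equal or different temperatures, is the overlap of their centers. The main step is to show that every near-ground state lies close to an exact critical point.
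\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the location of the Gibbs measure of a mixed spherical spin glass in its energy landscape. Let $\nu(t)=\sum_{p\ge2}\gamma_p^2t^p$, with $\gamma_p\ge0$, have radius of convergence larger than $1$. Our only other assumption, in force throughout, is
\begin{equation}\label{eq:nonquad}
\gamma_p>0\quad\text{for some }p\ge3 .
\end{equation}
With i.i.d.\ standard Gaussian variables $J^{(p)}_{i_1,\dots,i_p}$, the Hamiltonian is
\[
H(x)=\frac1{\sqrt N}\sum_{p\ge2}\gamma_p\sum_{i_1,\dots,i_p=1}^NJ^{(p)}_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\R^N,\ |x|\le1,
\]
so that $\E H(x)H(y)=\nu(x\cdot y)/N$. Write $\Sp(q)=\{x:|x|^2=q\}$ and $\Sp=\Sp(1)$, and let $d\sigma$ be the uniform probability measure on $\Sp$. The Gibbs measure and the ground state energies are
\[
G_\beta(d\sigma)=Z^{-1}e^{\beta NH(\sigma)}d\sigma,\qquad \Es(q)=\lim_{N\to\infty}\E\max_{\Sp(q)}H .
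\]
A \emph{$q$-critical point} is a critical point of the restriction of $H$ to $\Sp(q)$. We define the sets of \emph{deep points}, the sets of \emph{deep critical points} and the \emph{bands} by
\begin{gather*}
\Deep_q(\eps)=\{x\in\Sp(q):H(x)\ge\Es(q)-\eps\},\qquad
\Crit_q(\eps)=\{x\in\Deep_q(\eps):x\text{ is $q$-critical}\},\\
\Band(m,\eps)=\{\sigma\in\Sp:|(\sigma-m)\cdot m|\le\eps\}.
\end{gather*}
(Compared with \cite{BSZ}, lengths are divided by $\sqrt N$, energies are divided by $-N$, and $q$ is a squared radius.)

Subag \cite{Su1} showed that at very low temperature the Gibbs measure of a pure model lives on bands around the deepest critical points. Ben Arous, Subag and Zeitouni \cite{BSZ} found that for mixed models the centers have to be $q$-critical, with $q<1$ depending on the temperature. They proved that subexponentially many such bands carry the Gibbs measure, and that each is a pure state. Their theorem requires $\beta$ to be large and $\nu$ to satisfy their Condition~M, which holds near the pure models and implies one step of replica symmetry breaking (1-RSB). The survey \cite{Su3} notes that the methods of \cite{Su1,BSZ} do not work in more general settings.

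Later work established parts of the picture for larger classes of models. For generic mixtures, Subag \cite{Su2} proved that the barycenters of the pure states are deep and \emph{approximately} critical. For all mixtures, Huang and Sellke \cite{HS} built trees of deep points whose bands attain the free energy, and they analyzed the deepest critical points of all strictly 1-RSB models. Dembo and Subag \cite{DS} used this analysis for models with finitely many steps of symmetry breaking. Sellke \cite{Se} showed that for even mixtures without full RSB endpoint behavior $H$ is uniformly concave near each deep point, so that a local maximum is nearby. He also showed that with full RSB endpoint behavior every deep point is marginally stable. In that case a small gradient says nothing about the presence of a critical point.

We remove the assumptions of \cite{BSZ} on both the mixture and the temperature.

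\subsection{Main results}
For a probability measure $\mu$ on $[0,\hat q]$, $\hat q<1$, put $\zeta(t)=\mu([0,t])$, $\hat\zeta(t)=\int_t^1\zeta$ and
\[
\cP(\mu)=\frac12\Big(\beta^2\int_0^1\nu''\hat\zeta\,dt+\int_0^{\hat q}\frac{dt}{\hat\zeta}+\log(1-\hat q)\Big).
\]
The free energy $F=\lim N^{-1}\E\log Z$ equals $\min\cP$ \cite{Ta,Ch}. The unique minimizer $\mu_\beta$ is the Parisi measure. For a positive function $\varphi$ let
\[
g_\varphi(q)=\nu(q)-\int_0^q\frac{q-t}{\varphi(t)^2}\,dt .
\]
Let $\varphi_\beta=\beta\hat\zeta$ for the measure $\mu_\beta$, let $g=g_{\varphi_\beta}$, and set
\[
S=S_\beta=\{q\in[0,1):g(q)=\max g\},\qquad \qs=\qs(\beta)=\max S .
\]
By Talagrand's optimality criterion, recalled in Section~\ref{sec:prelim}, $\supp\mu_\beta\subset S$. The first theorem therefore applies to every nonzero point of $\supp\mu_\beta$, and in particular to the rightmost one.

\begin{thm}[Support of the Gibbs measure]\label{thm:support}
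Let $\beta>0$ and $q\in S\setminus\{0\}$. There are $\eps_N\to0$ such that the following hold for $\Crit_\star=\Crit_q(\eps_N)$.
\begin{enumerate}
\item The number of centers is subexponential: $N^{-1}\log|\Crit_\star|\to0$ in probability.
\item Their bands carry the Gibbs measure:
\[
\lim_{N\to\infty}\E\, G_\beta\Big(\bigcup_{m\in\Crit_\star}\Band(m,\eps_N)\Big)=1 .
\]
\end{enumerate}
Moreover, for fixed $\eps>0$, the expected mass outside $\bigcup_{m\in\Crit_q(\eps)}\Band(m,\eps)$ is exponentially small in $N$.
\end{thm}

For $q=\qs$, the centers determine all overlaps.

\begin{thm}[Pure states and their overlaps]\label{thm:states}
Let $\beta,\beta'>0$, possibly equal, and suppose that $\qs=\qs(\beta)$ and $\qs'=\qs(\beta')$ are positive. Given $H$, sample $\sigma$ from $G_\beta$ and $\sigma'$ from $G_{\beta'}$ independently. For every $\delta>0$ there are $\eps,c>0$ such that, for large $N$,
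\[
\PP\left\{\begin{array}{c}\exists\, m\in\Crit_{\qs}(\eps),\ m'\in\Crit_{\qs'}(\eps):\\[2pt]
\sigma\in\Band(m,\eps),\ \sigma'\in\Band(m',\eps),\ |\sigma\cdot\sigma'-m\cdot m'|>\delta\end{array}\right\}\le e^{-cN}.
\]
\end{thm}

For $\beta=\beta'$ and $m=m'$, this says that two samples from one band have overlap $\qs$, that is, the states are pure. For $\beta\ne\beta'$, it shows for every mixture that temperature chaos is equivalent to the orthogonality of the centers of the two samples.

Behind Theorem~\ref{thm:support} is the following statement about the landscape, in which no temperature appears.

\begin{thm}[Deep points are close to critical points]\label{thm:deep}
For every $q\in(0,1]$ and $\delta>0$ there are $\eps,c>0$ such that, for large $N$, with probability at least $1-e^{-cN}$:
\begin{enumerate}
\item $|\Crit_q(\eps)|\le e^{\delta N}$;
\item every point of $\Deep_q(\eps)$ is within distance $\delta$ of a point of $\Crit_q(\delta)$.
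\end{enumerate}
\end{thm}

Assumption \eqref{eq:nonquad} is necessary for Part (2). When $\nu(t)=t^2$ the critical points are the eigenvectors of a GOE matrix, and the normalized sum of the top two is deep but far from all of them.

\begin{rem}
The following are not claimed.
(i) The count in Theorem~\ref{thm:support} holds in probability, whereas under Condition~M it holds in expectation \cite{BSZ}.
(ii) Distinct centers need not be orthogonal. By \cite{HS} and Theorem~\ref{thm:deep}, every element of $S$ occurs asymptotically as an overlap of deep $\qs$-critical points.
(iii) It can happen, for instance at a first order transition, that $\qs>\max\supp\mu_\beta$. Theorem~\ref{thm:support} then applies to both radii if they are nonzero, and Theorem~\ref{thm:states} only to $\qs$.
(iv) If $\qs$ is isolated in $S$, the centers on $\Sp(\qs)$ can be taken to be local maxima (Proposition~\ref{prop:isolated}). We do not know whether this is always possible.
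\end{rem}

\section{Outline of proofs}

\subsection{Bands around deep points}
Subag \cite{Su2} showed that a band is centered at a deep point if it holds many samples with equal pairwise overlaps at no exponential cost. Thus it is enough to find such samples inside \emph{every} set that carries the full free energy. We do so in Section~\ref{sec:interp}, by resampling a small fraction of the disorder and running Guerra's interpolation \cite{Gu} on that fraction, restricted to the set. The remainder term has to be small, and this forces the overlaps to copy those of the interpolating cascade. The same argument for pairs of configurations, with the two-replica scheme of Talagrand \cite{Ta,PT}, excludes the overlaps outside $S$ that are above or just below $\qs$. Odd interactions are allowed.

\subsection{Critical points near deep points}
If $\qs$ is isolated in $S$, an excluded overlap acts as a barrier around each deep point, and there is a local maximum inside it (Section~\ref{sec:outer}).

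Otherwise $S$ contains an interval ending at $\qs$, and no such barrier is available. We then step back to a deep point $m$ on a slightly smaller sphere and look around it for points which are slightly less deep, but whose radial derivative is above the marginal value. Belius and Schmidt \cite{BS} discovered that two moments match for every mixture when critical points are counted by radial derivative alone. In Section~\ref{sec:moments} we use this on the section orthogonal to $m$. One more equation has to hold in the direction of $m$. The concavity of $\nu''^{-1/2}$ on intervals of $S$ is what makes it compatible with a radial derivative above the marginal value.

This yields exponentially many approximate critical points, each with a bounded number of Hessian eigenvalues that we do not control. In Section~\ref{sec:exact} we reveal a small part of the disorder in many steps. At each step we keep those points whose gradient and Hessian in the uncontrolled directions move toward a nondegenerate target. There are enough points for one to survive, and Newton's method applies to it. The selection rule is that of Blackwell's approachability theorem \cite{Bl}.

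\subsection{A comparison with the perturbative regime}
In \cite{BSZ} the expected number of deep critical points is subexponential, so that sums over them can be bounded by the Kac--Rice formula. We never take that expectation. Moments are used only on a small section, for points that are not the deepest. The deep critical points are counted in Section~\ref{sec:count}, conditionally on most of the disorder.

\section{The variational problem and replicated bands: notation and known results}\label{sec:prelim}

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-cN}$ for some $c>0$ and all large $N$. Constants $c,C>0$ may change from line to line. They depend on $\nu,\beta,q$ and on parameters that have been fixed, and never on $N$. Free energies and maxima of $H$ concentrate w.o.p., and we use this without comment.

Let $\|f\|_k$ be the largest operator norm on the unit ball of the derivatives of $f$ of order at most $k$. By \cite[Appendix B]{BSZ} and Gaussian concentration,
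\begin{equation}\label{eq:bound}
\PP(\|H\|_5>C)\le e^{-N}.
\end{equation}
We often write, with $s$ small and $H^0,H^1$ independent copies of $H$,
\begin{equation}\label{eq:split}
H=\sqrt{1-s}\,H^0+\sqrt s\,H^1 .
\end{equation}

We use two optimality criteria.
\begin{itemize}
\item[(P1)] \cite[Proposition 2.1]{Ta}. A measure $\mu$ minimizes $\cP$ if and only if it is supported on the maximizers of $g_{\beta\hat\zeta}$ in $[0,1)$.
\item[(P2)] \cite[Theorems 1 and 2]{CS}, see also \cite[Section 2]{HS}. $\Es(q)$ is the minimum of $\frac12\int_0^q(\nu''\varphi+1/\varphi)$ over positive, nonincreasing, concave $\varphi$ on $[0,q]$. The minimizer is unique and Lipschitz. It is characterized by three conditions: $g_\varphi'(q)=0$; $g_\varphi\le g_\varphi(q)$ on $[0,q]$; and the measure with distribution function $-\varphi'$ is supported on $\{g_\varphi=g_\varphi(q)\}$.
\end{itemize}
For $q\in(0,1)$, let $F_q$ be the free energy at $\beta$ of the mixture $\nu(q+(1-q)t)-\nu(q)-\nu'(q)(1-q)t$, and set
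\[
T(q)=\tfrac12\log(1-q)+F_q,\qquad E(q)=\frac12\int_0^q\Big(\nu''\varphi_\beta+\frac1{\varphi_\beta}\Big).
\]
The next lemma collects facts that are essentially in \cite{JT,Su2,HS}.

\begin{lem}\label{lem:var}
Let $q\in(0,1)$.
\begin{enumerate}
\item $0\in\supp\mu_\beta$. Hence $g\le0$ and $S=\{g=0\}$.
\item If $S$ accumulates at $q$ from the left, then $[q-\delta_0,q]\subset S$ for some $\delta_0\in(0,q)$.
\item $\Es(q)\le E(q)$, with equality if and only if $q\in S$.
\item $T(q)\le F-\beta E(q)$, with equality if $q\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $q_0=\min\supp\mu_\beta>0$. On $[0,q_0]$ the function $\varphi_\beta$ is constant, so $g'$ is strictly convex there by \eqref{eq:nonquad}. As $g'(0)=g'(q_0)=0$, we get $g(q_0)<g(0)$, contrary to (P1).

(2) The function $k=\nu''^{-1/2}$ is analytic near $q$. So it is either strictly convex or concave on some $[q-\delta_0,q]$ with $q-\delta_0\in S$. Note that $g''$ has the sign of $\varphi_\beta-k$. In the first case $\varphi_\beta-k$ is strictly concave and has at most two zeros, which contradicts Rolle's theorem. In the second case, consider a gap of $S$ in this interval. There $\varphi_\beta$ is affine, so $\varphi_\beta-k$ is convex, and it is nonpositive at the endpoints because they maximize $g$. Hence $g$ is concave, and so nonnegative, on the gap. This is a contradiction.

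(3) By (1), the restriction of $\varphi_\beta$ to $[0,q]$ satisfies the conditions of (P2) exactly when $q\in S$.

(4) Let $\zeta$ be the distribution function of $\mu_\beta$. At $\zeta(q+(1-q)t)$, the functional that defines $F_q$ takes the value $F-\beta E(q)-\frac12\log(1-q)$. If $q\in S$, the function in (P1) for this choice is $g(q+(1-q)t)$, so the choice is optimal.
\end{proof}

For $m\in\Sp(q)$, let $B_k(m,\eta)$ be the set of $(\sigma^1,\dots,\sigma^k)\in\Band(m,\eta)^k$ with $|\sigma^i\cdot\sigma^j-q|<\eta$ for all $i\ne j$.

\begin{prop}[Subag {\cite[Propositions 1 and 4]{Su2}}]\label{prop:TAP}
For $q\in(0,1)$ and $\eps>0$ there is $\eta_0>0$ such that, for fixed $\eta\le\eta_0$ and $k\ge1/\eta_0$, w.o.p.
\[
\sup_{m\in\Sp(q)}\Big|\frac1{kN}\log G_\beta^{\otimes k}(B_k(m,\eta))-\big(\beta H(m)+T(q)-F\big)\Big|\le\eps .
\]
\end{prop}

In \cite{Su2} this is stated for all sufficiently slow sequences $\eta_N\to0$, $k_N\to\infty$, and the form above follows by a diagonal argument. Combining it with Lemma~\ref{lem:var}, we get the following. For $q\in S\setminus\{0\}$ and any $\eta,c>0$, there is $\eps>0$ such that w.o.p.
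\begin{equation}\label{eq:heavy}
G_\beta(\Band(m,\eta))>e^{-cN}\quad\text{for all }m\in\Deep_q(\eps).
\end{equation}

\section{Interpolation on subsets of the sphere}\label{sec:interp}

Put $\theta(t)=t\nu'(t)-\nu(t)$ and $\Delta(u,t)=\nu(u)-u\nu'(t)+\theta(t)$. For $u,t\ge0$ we have $\Delta(u,t)\ge0$, with equality only if $u=t$. This section proves two propositions.

\begin{prop}\label{prop:bands}
Let $q\in S\setminus\{0\}$ and $\eps>0$. For some $c>0$, w.o.p.\ the complement of $\bigcup_{m\in\Deep_q(\eps)}\Band(m,\eps)$ has $G_\beta$-mass at most $e^{-cN}$.
\end{prop}

\begin{prop}\label{prop:pairs}
Let $q\in(0,1)\setminus S$ satisfy
\begin{equation}\label{eq:neartop}
\nu'(\qs)-\nu'(q)<\theta(q).
\end{equation}
For some $\eta,c>0$, w.o.p.\ $G_\beta^{\otimes2}(|\sigma\cdot\sigma'-q|\le\eta)\le e^{-cN}$. Moreover, for every $\delta>0$ there is $c>0$ such that w.o.p.\ $G_\beta^{\otimes2}(\sigma\cdot\sigma'\ge\qs+\delta)\le e^{-cN}$.
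\end{prop}

Both come from one lemma. Let $q\in(0,1)$, and suppose that either $n=1$ and $q\in S$, or $n=2$ and \eqref{eq:neartop} holds. Write $\omega=(\sigma_a)_{a\le n}$ for points of $\Sp^n$, and $Z(A)=\int_Ae^{\beta N\sum_aH(\sigma_a)}d\omega$. Let $\E_0$ denote expectation given $H^0$ in \eqref{eq:split}.

\begin{lem}\label{lem:subset}
Let $\eps>0$. For every small enough $s$ there is $\eta>0$ such that w.o.p.\ $H^0$ has the following property. Let $A\subset\Sp^n$ be a Borel set, which may depend on $H^0$ and which lies in $\{|\sigma_1\cdot\sigma_2-q|\le\eta\}$ if $n=2$. If
\begin{equation}\label{eq:full}
\E_0\log Z(A)\ge N(nF-\eta^2),
\end{equation}
then there are $\omega\in A$ and $m\in\Sp(q)$ with $\sigma_1\in\Band(m,\eps)$ and $H^0(m)\ge E(q)-\eps$.
\end{lem}

\begin{proof}[Proof of Propositions \ref{prop:bands} and \ref{prop:pairs}]
If \eqref{eq:full} fails w.o.p.\ for a set $A$, then concentration in $H^1$ gives $G_\beta^{\otimes n}(A)\le e^{-N\eta^2/2}$ w.o.p.

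For Proposition~\ref{prop:bands}, let $A$ consist of the points that lie in no $\Band(m,\eps)$ with $m\in\Sp(q)$ and $H^0(m)\ge\Es(q)-\eps/2$. Since $E(q)=\Es(q)$, the lemma shows that \eqref{eq:full} fails. For small $s$, \eqref{eq:bound} gives $|H-H^0|\le\eps/2$ w.o.p., so all these centers $m$ lie in $\Deep_q(\eps)$.

For Proposition~\ref{prop:pairs}, take $\eps=(E(q)-\Es(q))/2>0$. W.o.p.\ there is no $m$ as in the lemma, so \eqref{eq:full} fails for $A=\{|\sigma_1\cdot\sigma_2-q|\le\eta\}$. This applies to every $q\in(\qs,1)$. As $H$ is bounded, the set $\{\sigma\cdot\sigma'\ge1-\eta\}$ has mass at most $(C\eta)^{N/2}$. The last claim follows by compactness.
\end{proof}

\subsection{The interpolating model}
Let $\mu$ be a probability measure with atoms $0=q_0<\dots<q_r\le\max(q,\qs)$ and no other mass, where $q=q_l$ for some $l$. Put $\zeta_j=\mu([0,q_j])$. Let $\tilde\zeta_j=\zeta_j/n$ for $j<l$ and $\tilde\zeta_j=\zeta_j$ for $j\ge l$, and let $\tilde\mu$ be the measure with the same atoms and these distribution values. Let $(v_\alpha)_{\alpha\in\mathbb N^r}$ be the weights of the Ruelle cascade with parameters $\tilde\zeta_0<\dots<\tilde\zeta_{r-1}$, and let $\alpha\wedge\alpha'$ be the length of the longest common initial segment.

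We need two standard facts \cite[Chapters 2 and 4]{Pa2}. Attach i.i.d.\ variables to the vertices of the tree, and let $X_\alpha$ be a fixed function $X_r$ of the variables on the path to $\alpha$, with $\E e^{|X_r|}<\infty$.
\begin{itemize}
\item[(R1)] $\E\log\sum_\alpha v_\alpha e^{X_\alpha}=X_0$, where $X_j=\tilde\zeta_j^{-1}\log\E\, e^{\tilde\zeta_jX_{j+1}}$ and the expectation is over the variable at depth $j+1$.
\item[(R2)] If $\alpha^1,\alpha^2,\dots$ are sampled with weights proportional to $v_\alpha e^{X_\alpha}$, the averaged law of $(\alpha^i\wedge\alpha^j)$ does not depend on $X_r$. The law of $q_{\alpha^1\wedge\alpha^2}$ is $\tilde\mu$ and, by the Ghirlanda--Guerra identities for the cascade,
\begin{equation}\label{eq:pattern}
\PP(\alpha^i\wedge\alpha^j=l\text{ for all }i<j\le k)=\prod_{i=1}^{k-1}\big(\tilde\zeta_l-\tilde\zeta_{l-1}/i\big).
\end{equation}
\end{itemize}

Let $Q_j$ be the $n\times n$ matrix with diagonal entries $q_j$ and off-diagonal entries $\min(q_j,q)$. Let $z^a_\alpha\in\R^N$, $a\le n$, be centered Gaussian vectors with $\Cov(z^a_\alpha,z^b_{\alpha'})=N^{-1}\nu'(Q^{ab}_{\alpha\wedge\alpha'})I$. They are sums of independent increments along the paths. For $n=2$ the increments of $z^1$ and $z^2$ agree up to depth $l$ and are independent afterwards. For $s\in(0,1]$ and $t\in[0,s]$ set
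\begin{align*}
K_t(\omega,\alpha)&=\beta N\sum_{a\le n}\big(\sqrt{1-s}\,H^0(\sigma_a)+\sqrt t\,H^1(\sigma_a)+\sqrt{s-t}\,z^a_\alpha\cdot\sigma_a\big)+h(\omega),\\
\Psi_A(t)&=\frac1N\E_0\log\sum_\alpha v_\alpha\int_Ae^{K_t(\omega,\alpha)}d\omega .
\end{align*}
Here $A$ has positive measure and satisfies the overlap constraint of Lemma~\ref{lem:subset}, with $\eta$ small, and $h$ is an independent perturbation chosen below. Denote the corresponding Gibbs average by $\langle\cdot\rangle_t$. For two replicas $(\omega,\alpha)$ and $(\omega',\alpha')$ let
\[
M_{ab}=\sigma_a\cdot\sigma'_b,\qquad D_j(M)=\sum_{a,b\le n}\Delta(M_{ab},Q_j^{ab}),\qquad D=D_{\alpha\wedge\alpha'}(M).
\]
Gaussian integration by parts and (R2) give
\begin{equation}\label{eq:deriv}
\Psi_A'(t)=\frac{\beta^2}2\big(nc_\mu-\E_0\langle D\rangle_t+O(\eta^2)\big),\qquad c_\mu=\nu(1)-\nu'(q_r)+\int\theta\,d\mu .
\end{equation}
For $n=2$ we used two facts. The off-diagonal terms of a single replica contribute $2\Delta(\sigma_1\cdot\sigma_2,q)-2\theta(q)$, and $\int(\theta(u)+\theta(\min(u,q)))\,d\tilde\mu(u)=\theta(q)+\int\theta\,d\mu$.

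\subsection{The sign of the remainder}
Let $\cK$ be the set of symmetric positive semidefinite $n\times n$ matrices with entries in $[-1,1]$. That a perturbation can push overlap matrices into $\cK$ is due to Panchenko \cite{Pa3}. We derive the version we need from the scalar positivity principle.

\begin{lem}\label{lem:sign}
\begin{enumerate}
\item For $M\in\cK$ and all $j$ we have $D_j(M)\ge0$. Moreover, $D_l(M)\ge\min\{\Delta(M_{11},q),2\theta(q)\}$.
\item One can choose $h$ so that $\E_0\langle\mathbf 1\{\operatorname{dist}(M,\cK)>\eta^2\}\rangle_t\le\eta^2$ for all $H^0$, $A$ and $t$. Given some auxiliary variables, $h$ is centered Gaussian, with variance bounded uniformly in $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is clear if all entries of $M$ are nonnegative. So let $n=2$ and $M_{12}=-u<0$. Put $w=(M_{11}+M_{22})/2\in[u,1]$ and $y=\min(q_j,q)$. We have $\nu(-u)\ge-\nu(u)$ and $\nu(w)-\nu(u)\ge\nu(w-u)$. By convexity on $[0,1]$,
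\begin{align*}
\tfrac12D_j(M)&\ge\Delta(w,q_j)+\Delta(-u,y)\\
&\ge\Delta(w-u,y)+\theta(q_j)-w\big(\nu'(q_j)-\nu'(y)\big)\ge\theta(q_j)-\big(\nu'(q_j)-\nu'(y)\big).
\end{align*}
The right side equals $\theta(q_j)$ if $j\le l$, and is positive by \eqref{eq:neartop} if $j>l$.

(2) Talagrand's positivity principle, in the form of \cite[Theorem 1]{Pa1}, says the following. For every $\eps>0$ there is a field on the Euclidean unit sphere, conditionally centered Gaussian with variance bounded in terms of $\eps$ alone, with this property: after tilting any probability measure by the exponential of the field, two independent samples have scalar product at most $-\eps$ with averaged probability at most $\eps$.

Let $\pi$ map $A$ to a Euclidean unit sphere, and add this field, composed with $\pi$, to $h$. Then $\pi(\omega)\cdot\pi(\omega')>-\eps$ with probability at least $1-\eps$. Since the initial measure is arbitrary, we can do this for finitely many maps at once, using independent fields. We use the normalized vectors $\sum_a\lambda_a\sigma_a$ for rational $\lambda\ne0$. If $n=2$ we also use the complex tensors $((\sigma_1+i\sigma_2)/\sqrt2)^{\otimes j}$, $j\ge1$, viewed as real vectors. The corresponding inequalities are
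\[
\lambda^TM\lambda\ge0,\qquad\operatorname{Re}\big(M_{11}+M_{22}+i(M_{21}-M_{12})\big)^j\ge0 .
\]
A complex number all of whose powers have nonnegative real part is real. So these inequalities define $\cK$ inside $[-1,1]^{n\times n}$. By compactness, finitely many of them, holding up to a small error, force $\operatorname{dist}(M,\cK)\le\eta^2$.
\end{proof}

From now on $h$ is as in Lemma~\ref{lem:sign}. It changes $\Psi_A$ by $O(1/N)$, and the negative part of $D$ satisfies $\E_0\langle D^-\rangle_t\le C\eta^2$. The next lemma is Guerra's bound, stated in terms of $\cP$.

\begin{lem}\label{lem:guerra}
For $n=1$ and $t\in[0,1]$ let
\[
\Phi(t)=\frac1N\E\log\sum_\alpha v_\alpha\int_\Sp e^{\beta N(\sqrt tH(\sigma)+\sqrt{1-t}\,z_\alpha\cdot\sigma)}d\sigma+(1-t)\frac{\beta^2c_\mu}2 .
\]
Then $\limsup_N\Phi(t)\le\cP(\mu)$.
\end{lem}

\begin{proof}
By \eqref{eq:deriv} with $s=1$ and $A=\Sp$, and since $\eta$ is arbitrary, it suffices to treat $t=0$. Let $b(t)=1/\hat\zeta(0)+\beta^2\int_0^t\nu''\zeta$ and $b_r=b(q_r)$. We have $2|y|u\le|y|^2/b_r+b_ru^2$ and $b_ru^2+\log(1-u^2)\le b_r-1-\log b_r$. So, uniformly in $y\in\R^N$,
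\[
\frac2N\log\int_\Sp e^{Ny\cdot\sigma}d\sigma\le\frac{|y|^2}{b_r}+b_r-1-\log b_r+o(1).
\]
Take $y=\beta z_\alpha$. One step of (R1) is a Gaussian integral, which turns $N|y|^2/2b(q_{j+1})$ into $N|y|^2/2b(q_j)+\frac N2\int_{q_j}^{q_{j+1}}\beta^2\nu''/b$. Also
\[
\beta^2c_\mu=\beta^2\int_{q_r}^1\nu''\hat\zeta-q_rb_r+\int_0^{q_r}b .
\]
Put $w=b\hat\zeta$ and $\Lambda=w-1-\log w\ge0$. Then $\Lambda(0)=0$ and $\Lambda'=(w-1)\zeta\,(\beta^2\nu''/b-1/\hat\zeta)$. Collecting terms, we find that up to $o(1)$,
\begin{align*}
2\Phi(0)-2\cP(\mu)&\le\Lambda(q_r)+\int_0^{q_r}(1-w)\Big(\frac{\beta^2\nu''}b-\frac1{\hat\zeta}\Big)\\
&=\Lambda(q_r)-\int_0^{q_r}\frac{\Lambda'}\zeta=\sum_{j=1}^r\Lambda(q_j)\Big(\frac1{\zeta_j}-\frac1{\zeta_{j-1}}\Big)\le0 .\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Lemma \ref{lem:subset}}
Take $\eta_0\le\eps$ from Proposition~\ref{prop:TAP} with tolerance $\beta\eps/2$. Choose $k\ge1/\eta_0$ large and $\rho<\eta_0$ small so that the following holds. If $\sigma^1,\dots,\sigma^{2k}\in\Sp$ have pairwise overlaps within $\rho$ of $q$, and $m$ is the average of the first $k$ of them rescaled to lie on $\Sp(q)$, then all $2k$ points lie in $\Band(m,\eta_0)$. After that we take $s$ small, and then $\eta$ small.

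\emph{Step 1: choice of $\mu$.} The map $u\mapsto\cP((1-u)\mu_\beta+u\delta_q)$ is smooth, with derivative $-\beta^2g(q)/2$ at $u=0$. This derivative vanishes when $n=1$. In both cases the value at $u=\eta^n$ is therefore at most $F+C\eta^2$. Round this measure down to a fine grid containing $0$ and $q$. By Lemma~\ref{lem:var}(1) we obtain $\mu$ with an atom at $0$ and with
\[
\cP(\mu)\le F+C\eta^2,\qquad\tilde\zeta_l\ge c,\qquad\tilde\zeta_l-\tilde\zeta_{l-1}\ge\eta .
\]
(For $n=2$ the last difference is at least $\zeta_l/2$.)

\emph{Step 2: the remainder is small.} Let $\Psi(H^0)$ be the value of $\Psi_A(0)$ for $n=1$, $A=\Sp$ and $h=0$. We claim that $\Psi_A(0)\le n\Psi(H^0)+o(1)$. Enlarge $A$ to $\Sp^n$ and apply (R1). For $n=2$, the recursion splits into a sum of two one-replica recursions down to depth $l$. At depth $l$ the two summands coincide, and the halved parameters then preserve the factor $2$. This proves the claim.

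By Lemma~\ref{lem:guerra} and concentration, w.o.p.\ $\Psi(H^0)\le\cP(\mu)-s\beta^2c_\mu/2+\eta^2$. On the other hand, $\Psi_A(s)\ge nF-2\eta^2$ by \eqref{eq:full}. Integrating \eqref{eq:deriv}, we find $t\in[0,s]$ with $\E_0\langle|D|\rangle_t\le C\eta^2/s$. By Lemma~\ref{lem:sign},
\[
\E_0\big\langle\mathbf 1\{\alpha\wedge\alpha'=l,\ |M_{11}-q|>\rho\}\big\rangle_t\le C(\rho)\eta^2/s .
\]
For $2k$ replicas, the probability in \eqref{eq:pattern} is at least $c(k)\eta$, which is much larger when $\eta$ is small. Let $W\subset A^{2k}$ be the set of tuples whose first components have pairwise overlaps within $\rho$ of $q$. We conclude that $\E_0\langle\mathbf 1_W\rangle_t\ge c(k)\eta/2$.

\emph{Step 3: removing the auxiliary fields.} In this step $C$ does not depend on $k$, $s$ or $\eta$. Let $\Gamma$ be the probability measure on $A$ proportional to $\exp(\beta N\sqrt{1-s}\sum_aH^0(\sigma_a))\,d\omega$, and let $Y$ be the rest of $K_t$. Conditionally, $Y$ is centered Gaussian with variance at most $CsN$. By Jensen's inequality, $\sum_\alpha v_\alpha\int e^Yd\Gamma\ge e^{-sN}$ with probability $1-o(1)$. Bounding the numerator of $\langle\mathbf 1_W\rangle_t$ by its expectation, we get
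\[
c(k)\eta/4\le e^{Ck^2sN}\,\Gamma^{\otimes2k}(W).
\]
By Jensen's inequality in \eqref{eq:full}, with $\eta^2\le s$, the normalizing constant of $\Gamma$ is at least $e^{N(nF-Cs)}$. Hence w.o.p.\ $\Gamma\le e^{CsN}(G^0)^{\otimes n}$, where $G^0$ is the Gibbs measure of $H^0$.

By Fubini's theorem we can fix the first $k$ elements of a tuple in $W$, and with them the point $m$, so that $(G^0)^{\otimes k}(B_k(m,\eta_0))\ge e^{-Ck^2sN}$. Proposition~\ref{prop:TAP} and Lemma~\ref{lem:var}(4) give
\[
\beta H^0(m)\ge F-T(q)-\beta\eps/2-Cks\ge\beta(E(q)-\eps)
\]
for small $s$. The first element of the tuple is the required $\omega$. \qed

\section{The outermost bands and the isolated case}\label{sec:outer}

In this section $\qs>0$.

\begin{lem}\label{lem:deloc}
For every $\delta>0$ there are $\eta,c>0$ such that w.o.p., for all $m\in\Sp(\qs)$ and all $|v|\le1$,
\[
G_\beta\big\{\sigma\in\Band(m,\eta):|(\sigma-m)\cdot v|>\delta\big\}\le e^{-cN}.
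\]
\end{lem}

\begin{proof}
Let $\eta=\delta^2/4$ and $B=\{\sigma\in\Band(m,\eta):(\sigma-m)\cdot v>\delta\}$. If $G_\beta(B)>0$, the barycenter $y$ of $G_\beta(\cdot\,|B)$ satisfies
\[
|y|^2=\qs+2m\cdot(y-m)+|y-m|^2\ge\qs+2\eta .
\]
Since $|y|^2$ is the mean overlap of two samples from $G_\beta(\cdot\,|B)$, we get $G_\beta^{\otimes2}(\sigma\cdot\sigma'\ge\qs+\eta)\ge\eta\,G_\beta(B)^2$. Now apply Proposition~\ref{prop:pairs}, and repeat with $-v$.
\end{proof}

The lemma will be used through the identity
\begin{equation}\label{eq:identity}
\sigma\cdot\sigma'-m\cdot m'=(\sigma-m)\cdot\sigma'+(\sigma'-m')\cdot m .
\end{equation}

\begin{prop}\label{prop:isolated}
Suppose that $\qs$ is isolated in $S$. For every $\delta>0$ there is $\eps>0$ such that w.o.p.\ every point of $\Deep_{\qs}(\eps)$ is within $\delta$ of a local maximum of $H$ on $\Sp(\qs)$ that lies in $\Deep_{\qs}(\eps)$.
\end{prop}

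\begin{proof}
Choose $q\in(0,\qs)\setminus S$ that satisfies \eqref{eq:neartop} and $2(\qs-q)\le\delta^2$. Proposition~\ref{prop:pairs} gives $\eta$ and $c$. Lemma~\ref{lem:deloc}, with $\eta/2$ in place of $\delta$, gives a width $\eta'$; we may use the same $c$ in both. By \eqref{eq:heavy}, for small $\eps$, every $m\in\Deep_{\qs}(\eps)$ has $G_\beta(\Band(m,\eta'))>e^{-cN/4}$.

Suppose that $m,m'\in\Deep_{\qs}(\eps)$ and $m\cdot m'=q$. By \eqref{eq:identity},
\[
G_\beta^{\otimes2}(|\sigma\cdot\sigma'-q|\le\eta)\ge e^{-cN/2}-2e^{-cN}>e^{-cN},
\]
which is a contradiction. So for $m\in\Deep_{\qs}(\eps)$, the maximum of $H$ on the cap $\{x\in\Sp(\qs):x\cdot m\ge q\}$ is not attained on the boundary.
\end{proof}

\section{Moment computations: approximate critical points}\label{sec:moments}

In this section and the next we assume that $[q-\delta_0,q]\subset S$, with $0<\delta_0<q$. On this interval $g''=0$, so
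\begin{equation}\label{eq:frsb}
\nu''^{-1/2}=\varphi_\beta\ \text{ is concave},\qquad \Es'=E'=\sqrt{\nu''} .
\end{equation}
In particular $\nu$ is not a monomial.

\begin{prop}\label{prop:approx}
Let $d>0$ be small enough and put $a=q-d$. There are $\lambda>2\sqrt{\nu''(q)}$ and $c_0>0$ with the following property. For every $\eps'>0$ there is $\eps>0$ such that w.o.p., for every $m\in\Deep_a(\eps)$, there are at least $e^{c_0N}$ points $x_i\in\Sp(q)$ with
\[
|x_i-m|^2=d,\qquad|x_i\pm x_j|^2\ge d\quad(i\ne j),\qquad|\nabla H(x_i)-\lambda x_i|\le\eps' .
\]
\end{prop}

It will be essential that $\lambda$ and $c_0$ do not depend on $\eps'$.

\subsection{The model on a section}
Put $A_0=\nu''(a)$, $A_1=\nu''(q)$ and $\bar A=(\nu'(q)-\nu'(a))/d$. Fix a deterministic $m\in\Sp(a)$, and for $\tau\perp m$ let
\[
h(\tau)=H(m+\tau)-H(m)-\nabla H(m)\cdot\tau .
\]
On the unit sphere of $m^\perp$, the field $y\mapsto h(\sqrt d\,y)/(d\sqrt{\bar A})$ is a spherical model with mixture
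\[
\psi(t)=\frac{\nu(a+dt)-\nu(a)-\nu'(a)dt}{d^2\bar A},\qquad\psi'(1)=1,\qquad b:=\psi''(1)=A_1/\bar A .
\]
The equation $\nabla h(\tau)=\lambda\tau$ describes its critical points with radial derivative $X=\lambda/\sqrt{\bar A}$. Note that $X>2\sqrt b$ is the same as $\lambda>2\sqrt{A_1}$.

For $t\in(-1,1)$ define
\[
P_\pm=\frac{1\pm\psi'(t)}{1\pm t},\qquad B=\frac{P_++P_-}2,\qquad\Gamma=\sqrt{P_+P_-},\qquad Y=\frac{\Gamma^2+\psi''(t)B}{B+\psi''(t)},
\]
and for $X\ge2\sqrt b$ let
\begin{align*}
\Sigma(X)&=\frac12\log b-\frac{X^2(b-1)}{4b(b+1)}-\frac12\int_2^{X/\sqrt b}\sqrt{y^2-4}\,dy,\\
L_X(t)&=-\log\Gamma+X^2\Big(\frac1{b+1}-\frac1{b+Y}\Big).
\end{align*}
Consider the critical points with radial derivative within $w$ of $X>2\sqrt b$. Write $o_w(1)$ for terms that vanish as $N\to\infty$ and then $w\to0$. The following is \cite[Theorems 5 and 6]{BSZ}, with the energies optimized out as in \cite[Section 2]{BS}.
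\begin{itemize}
\item[(M1)] The expected number of these points is $\exp N(\Sigma(X)+o_w(1))$.
\item[(M2)] The expected number of pairs of them with overlap in an interval $I\subset(-1,1)$ is at most $\exp N(2\Sigma(X)+\sup_IL_X+o_w(1))$.
\end{itemize}

\subsection{Matching of moments}
For all non-quadratic mixtures, Belius and Schmidt \cite{BS} proved that $L_X\le0$ on $[0,1)$ whenever $\Sigma(X)\ge0$. We need a quadratic bound on $(-1,1)$, which for small $d$ has a short proof.

\begin{lem}\label{lem:match}
Let $d$ be small and $X_1^2=4b(1+d^{5/2})$. Then $\Sigma>0$ on $[2\sqrt b,X_1]$. Moreover, for some $c=c(d)>0$ and all $X$ in this interval, $L_X(t)\le-c(1-X^2/X_1^2)t^2$ on $(-1,1)$.
\end{lem}

\begin{proof}
The number $\iota=b-1$ is positive and of exact order $d$. On $[-1,1]$ the function $\psi''(t)=1+\iota(2t-1)+O(d^2)$ is positive, increasing and convex. With $y=(b-1)/(b+1)$ we have $\Sigma(2\sqrt b)=\operatorname{artanh}y-y\ge y^3/3$. Raising $X$ to $X_1$ lowers $\Sigma$ by $O(d^{7/2})$, which proves the first claim.

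From $|\psi'(t)|\le\psi''(0)|t|+(1-\psi''(0))t^2$ we get $\Gamma^2\ge1+(1-\psi''(0))t^2/2$. As $L_X$ is affine in $X^2$, it remains to show that $L_{X_1}\le0$. Let
\[
\ell(p)=-\log p+X_1^2\Big(\frac1{b+1}-\frac1{b+p}\Big),\qquad\ell(1)=0,\qquad\ell'(p)=\frac{4bp\,d^{5/2}-(p-b)^2}{p(p+b)^2}.
\]
Uniformly for bounded $z$, as $d\to0$,
\begin{equation}\label{eq:ell}
\ell(1+\iota z)=\frac{\iota^3}{12}\big((1-z)^3-1+o(1)\big).
\end{equation}
On $[1,\infty)$ we have $\ell'<0$ outside $[1+\iota/2,1+2\iota]$. Together with \eqref{eq:ell}, this gives $\ell\le0$ on $[1,\infty)$.

Suppose first that $\psi''(t)\le\Gamma$. Since $B\ge\Gamma$,
\[
Y=\psi''(t)+\frac{\Gamma^2-\psi''(t)^2}{B+\psi''(t)}\le\Gamma,
\]
and so $L_{X_1}(t)\le\ell(\Gamma)\le0$.

Suppose next that $\psi''(t)>\Gamma\ge1$. By convexity $\psi''(1/2)\le1$, so $t>1/2$. Replacing $\psi''(t)$ by the larger number $b$ can only increase $Y$, and this gives
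\[
\frac1{b+Y}\ge\frac12\Big(\frac1{b+P_+}+\frac1{b+P_-}\Big),\qquad 2L_{X_1}(t)\le\ell(P_+)+\ell(P_-).
\]
Uniformly in $t\in(1/2,1)$, we have $P_-=1+\iota t+O(d^2)$ and $P_+=1-\iota\,t(1-t)/(1+t)+O(d^2)$. By \eqref{eq:ell},
\[
\ell(P_+)+\ell(P_-)\le\frac{\iota^3}{12}\big((7/6)^3+(1/2)^3-2+o(1)\big)<0 .\qedhere
\]
\end{proof}

\subsection{The direction of the center}
Fix $d$ and put $\lambda_0=2\sqrt{A_0}$. On $\mathcal S_m=\{\tau\perp m:|\tau|^2=d\}$ consider the vector field
\[
V_H(\tau)=\nabla H(m+\tau)-\nabla H(m)-\lambda\tau-(\lambda-\lambda_0)m .
\]
By the overlap of $\tau,\tau'\in\mathcal S_m$ we mean $t=\tau\cdot\tau'/d$. Pairs are ordered and may be diagonal.

\begin{lem}\label{lem:fixed}
There are $\lambda>2\sqrt{A_1}$ and $c_0>0$ such that, for every $\eta>0$ and large $N$, the following event has probability at least $e^{-N}$. There is a nonempty finite set $\cW\subset\mathcal S_m$ on which $|V_H|\le\eta$, such that at most a fraction $\eta$ of its pairs have $|t|>\eta$, and at most a fraction $e^{-2c_0N}$ have $t>1/2$.
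\end{lem}

\begin{proof}
The component of $V_H$ in $m^\perp$ is $\nabla h(\tau)-\lambda\tau$. The other component vanishes when
\[
K(\tau):=m\cdot(\nabla H(m+\tau)-\nabla H(m))=(\lambda-\lambda_0)a .
\]
Let $R(\tau)=\tau\cdot\nabla h(\tau)$. From
\begin{equation}\label{eq:cov}
N\Cov(u\cdot\nabla H(x),u'\cdot\nabla H(x'))=\nu'(x\cdot x')\,u\cdot u'+\nu''(x\cdot x')(u\cdot x')(u'\cdot x)
\end{equation}
we get $N\Var R=d^2(\bar A+A_1)$ and $N\Cov(K,R)=ad(A_1-A_0)$. So the required value of $K$ exceeds $\E[K\,|\,R=\lambda d]$ by
\[
\kappa=\frac{a\lambda_0}{\lambda_1}(\lambda-\lambda_1),\qquad\text{where}\quad\lambda_1=\lambda_0\frac{\bar A+A_1}{\bar A+A_0}.
\]
A direct computation gives
\[
\frac{\lambda_1}{2\sqrt{A_1}}-1=\frac{(\sqrt{A_1}-\sqrt{A_0})(\sqrt{A_0A_1}-\bar A)}{\sqrt{A_1}\,(\bar A+A_0)} .
\]
The right side is $O(d^3)$. It is also nonnegative. Indeed, by \eqref{eq:frsb}, $\nu''^{-1/2}$ lies above its chord on $[a,q]$, and the inverse square of the chord has mean $\sqrt{A_0A_1}$. Thus $\lambda_1/\sqrt{\bar A}\in[2\sqrt b,X_1)$. We will take $\lambda$ slightly above $\lambda_1$ and obtain the small excess $\kappa$ from an independent field.

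Expand $h$ and $K$ in powers of $\tau$. Terms of different degrees are independent. If $H_p$ is the part of $H$ of degree $p$, the quadratic terms are $\frac12\sum_p\nabla^2H_p(m)(\tau,\tau)$ and $\frac12\sum_p(p-2)\nabla^2H_p(m)(\tau,\tau)$. The matrices $\nabla^2H_p(m)|_{m^\perp}$ are independent multiples of GOE matrices, and at least two of them are nonzero. By linear regression, $K=K_1+K_2$, where $K_1$ is independent of $(h,K_2)$ and has covariance $vt^2/N$ for some $v>0$.

By Lemma~\ref{lem:match} we can fix $\lambda>\lambda_1$ so close to $\lambda_1$ that, with $X=\lambda/\sqrt{\bar A}$ and some $c_1>0$,
\[
\Sigma':=\Sigma(X)-\frac{\kappa^2}{2v}>0,\qquad L_X(t)+\frac{\kappa^2t^2}v\le-c_1t^2\quad(|t|<1).
\]
Let $\cW$ be the set of critical points of $h$ on $\mathcal S_m$ whose normalized radial derivative is within $w$ of $X$, and at which $|K_1-\kappa|\le w$ and $|K_2-\E[K_2\,|\,R]|\le w$. Then $|V_H|\le Cw$ on $\cW$.

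The variable $K_2(\tau)-\E[K_2(\tau)\,|\,R(\tau)]$ has variance $O(1/N)$. It is independent of $R(\tau)$. It is also independent of the first and second Euclidean derivatives of $h$ at $\tau$ in directions orthogonal to $\tau$, since the covariance of $K_2$ or $R$ with $h$ is a function of the scalar product. So the last condition multiplies the Kac--Rice integral by $1-o(1)$, and (M1) gives $\E|\cW|=\exp N(\Sigma'+o_w(1))$.

Two points with overlap $t$ both satisfy the condition on $K_1$ with probability at most $\exp(-N(\kappa-w)^2/v(1+t^2))$. Apply (M2) on a fine partition of $(-1,1)$, and bound the number of pairs with $t=\pm1$ by $2|\cW|$. For $u\in[0,1)$, the expected number of pairs with $|t|\ge u$ is then at most
\[
(\E|\cW|)^2\exp\big(-N\min(\Sigma',c_1u^2)+No_w(1)\big).
\]
With $u=0$, the Paley--Zygmund inequality shows that $|\cW|\ge\E|\cW|/2$ with probability $e^{-No_w(1)}$. Now apply Markov's inequality with $u=\eta$ and with $u=1/2$, and take $w$ small. The lemma follows with $c_0=\min(\Sigma',c_1/4)/4$.
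\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}
We pass from one center to all centers by a form of the uniform concentration idea of \cite{Su2}. Take an $\eps'$-net of $\Sp(a)$. Apply Lemma~\ref{lem:transfer} to the events of Lemma~\ref{lem:fixed} at the points of the net. W.o.p., for each net point $m$ we can write $H=\tilde H+f$, where $\tilde H$ has a set $\cW$ as in Lemma~\ref{lem:fixed} and $\|f\|_\nu\le K_0$. The constant $K_0$ depends on $\eps'$ but not on $\eta$.

For $\tau\in\cW$, let $u_\tau$ be a unit vector in the direction of $\nabla f(m+\tau)-\nabla f(m)$, and let $\ell_\tau$ be the linear functional $f'\mapsto u_\tau\cdot(\nabla f'(m+\tau)-\nabla f'(m))$. Put $x=m+\tau$ and $x'=m+\tau'$. By \eqref{eq:cov}, $N$ times the covariance of $\ell_\tau$ and $\ell_{\tau'}$, evaluated on an independent copy of $H$, equals
\begin{multline*}
\big(\nu'(a+dt)-\nu'(a)\big)u_\tau\cdot u_{\tau'}+\big(\nu''(a+dt)-\nu''(a)\big)(u_\tau\cdot x')(u_{\tau'}\cdot x)\\+\nu''(a)(u_\tau\cdot\tau')(u_{\tau'}\cdot\tau).
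\end{multline*}
The first two terms are $O(|t|)$, so their average over pairs is $O(\eta)$. The average of $\tau\tau^T$ over $\cW$ has Hilbert--Schmidt norm $O(\sqrt\eta)$, so the third term has average $O(\sqrt\eta)$. By \eqref{eq:CM} applied to the average of the $\ell_\tau$, the average of $|\nabla f(m+\tau)-\nabla f(m)|$ over $\cW$ is at most $CK_0\eta^{1/4}$. For small $\eta$ we conclude that $|V_H|\le\eps'$ on at least half of $\cW$.

By Tur\'an's theorem, this half contains $e^{2c_0N}/4$ points with pairwise overlaps at most $1/2$. A small rotation and \eqref{eq:bound} give such a family for every $m\in\Sp(a)$, with $|V_H|\le C\eps'$. The points $x_i=m+\tau_i$ have the required distances.

Finally, w.o.p.\ $H(x)-E(|x|^2)\le\eps$ whenever $|x|^2\in[q-\delta_0,q]$. This function has bounded second derivatives, and it is at least $-\eps$ at any $m\in\Deep_a(\eps)$. So its gradient at $m$, which is $\nabla H(m)-\lambda_0m$ by \eqref{eq:frsb}, is $O(\sqrt\eps)$. Hence $|\nabla H(x_i)-\lambda x_i|\le C\eps'+C\sqrt\eps$, and it remains to rename $\eps'$. \qed

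\section{From approximate to exact critical points}\label{sec:exact}

\begin{prop}\label{prop:exact}
Suppose that $[q-\delta_0,q]\subset S$. For every small enough $d>0$ there is $\eps>0$ such that w.o.p.\ every point of $\Deep_{q-d}(\eps)$ is within $4\sqrt d$ of a $q$-critical point.
\end{prop}

In this section $\gamma,\rho,c_0,C_1>0$ and an integer $r\ge1$ are fixed. Constants may depend on them, but not on $s$.

\subsection{Reduction to finitely many directions}
For $x\in\Sp(q)$ we use the chart
\[
\chi_x(y)=\sqrt{1-|y|^2/q}\;x+y,\qquad y\in x^\perp,\quad|y|\le\sqrt q/2 .
\]
For a function $\Phi$ on the unit ball, $f=\Phi\circ\chi_x$ satisfies
\begin{equation}\label{eq:hess}
\nabla^2f(0)=\nabla^2\Phi(x)|_{x^\perp}-q^{-1}(x\cdot\nabla\Phi(x))\,I .
\end{equation}
Let $x^\perp=U\oplus W$ be an orthogonal decomposition with $\dim U=r$, and identify $U$ with $\R^r$. Suppose that, for a small constant $\rho_0$,
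\begin{equation}\label{eq:class}
\|\Phi\|_5\le2C_1,\qquad|\nabla f(0)|\le\rho_0,\qquad\nabla^2f(0)|_W\le-\gamma/2 .
\end{equation}
For $u\in U$ with $|u|\le\rho_0$, the function $w\mapsto f(u+w)$ is uniformly concave on a fixed small ball of $W$. It has a unique critical point $w(u)$ there, and $|w(u)|\le C(|\nabla f(0)|+|u|)$. Set
\[
\mathsf c(u)=\chi_x(u+w(u)),\qquad e_\Phi=\Phi\circ\mathsf c,\qquad J(\Phi)=\big(\nabla e_\Phi(0),\nabla^2e_\Phi(0)\big).
\]
We give the space of pairs (vector, symmetric matrix) its Euclidean norm. If $\nabla e_\Phi(u)=0$, then $\mathsf c(u)$ is a $q$-critical point of $\Phi$.

Differentiating the equation $\nabla_Wf(u+w(u))=0$ bounds the derivatives of $w$, $\mathsf c$ and $e_\Phi$ up to order three by $C$. Only operator norms enter, so the bounds do not depend on $N$. The same holds jointly in $(u,t)$ for $\Phi+t\Phi'/\|\Phi'\|_5$. Since $w(u)$ is a critical point, the derivative of $e_{\Phi+t\Phi'}$ at $t=0$ is $\Phi'\circ\mathsf c$. So if both $\Phi$ and $\Phi+\Phi'$ satisfy \eqref{eq:class}, then
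\begin{equation}\label{eq:linear}
J(\Phi+\Phi')=J(\Phi)+\cL_\Phi(\Phi')+O(\|\Phi'\|_5^2),\qquad\cL_\Phi(\Phi')=\big(\nabla(\Phi'\circ\mathsf c)(0),\nabla^2(\Phi'\circ\mathsf c)(0)\big).
\end{equation}
For deterministic $\Phi$, $\cL_\Phi(H)$ is a centered Gaussian vector with covariance $O(1/N)$.

\begin{lem}\label{lem:sep}
Fix $p\ge3$ with $\gamma_p>0$. There is $\rho'>0$ with the following property. Let $\mathsf c_0,\dots,\mathsf c_p$ be deterministic maps as above, with $|\mathsf c_i(0)\pm\mathsf c_j(0)|\ge\rho/2$ for $i\ne j$. Let $\cL_i$ be the corresponding operators, and let $\Lambda_i$ be unit vectors. Then for some $i\ne j$,
\[
N\Var\big(\Lambda_i\cdot\cL_i(H)-\Lambda_j\cdot\cL_j(H)\big)\ge\rho'^2 .
\]
\end{lem}

\begin{proof}
The left side is at least $\gamma_p^2|T_i-T_j|^2$, where $T_i$ is the symmetric tensor obtained by pairing $\Lambda_i$ with the first two derivatives of $\mathsf c_i(u)^{\otimes p}$ at $u=0$. Drop the index $i$, and let $\ell,\ell_j,\ell_{jk}$ be the linear forms given by $\mathsf c(0)$ and its derivatives. As a polynomial,
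\[
T=p\,\ell^{p-2}\Big[(p-1)\sum\Lambda_{jk}\ell_j\ell_k+\ell\Big(\sum\Lambda_j\ell_j+\sum\Lambda_{jk}\ell_{jk}\Big)\Big].
\]
The $\ell_j$ are orthogonal to $\ell$, and their Gram matrix is at least the identity. If the bracket vanished, reduction modulo $\ell$ would give $\Lambda_{jk}=0$ for all $j,k$, and then $\Lambda_j=0$ for all $j$. So $T\ne0$, and $\ell$ divides $T$.

All the data lie in a subspace of dimension at most $(p+1)(1+r+r^2)$. Up to rotation they therefore range over a compact set that does not depend on $N$. If the lemma failed, a limit would give a nonzero polynomial of degree $p$ divisible by $p+1$ pairwise non-proportional linear forms, which is impossible.
\end{proof}

\subsection{Selection along the disorder}
Call $(x,U)$ an \emph{$s$-seed} of $\Phi$ if
\[
|\nabla f(0)|\le s^{1/3},\qquad\nabla^2f(0)|_W\le-\gamma,\qquad|\nabla e_\Phi(0)|\le s^{2/3}.
\]

\begin{lem}\label{lem:steer}
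Let $s$ be small and $N$ large. Let $\Phi$ be deterministic with $\|\Phi\|_5\le C_1$, and suppose that it has at least $e^{c_0N}/2$ $s$-seeds $(x_i,U_i)$ with $|x_i\pm x_j|\ge\rho$ for $i\ne j$. Then, with probability at least $1-\exp(-cs^{2/3}N)$, the function $\Phi+\sqrt sH$ has a $q$-critical point within $\rho$ of some $x_i$.
\end{lem}

\begin{proof}
Let $L=\lceil s^{-2/3}\rceil$ and $\vartheta=c_0/2L$. With independent copies $H_1,\dots,H_L$ of $H$, put $\Phi_l=\Phi+\sqrt{s/L}\,(H_1+\dots+H_l)$. Then $\Phi_L$ has the law of $\Phi+\sqrt sH$. By \eqref{eq:bound}, outside an event of probability $2Le^{-N}$ we have $\|H_l\|_5\le C$ and $\|\Phi_l-\Phi\|_5\le C\sqrt s$ for all $l$. We stop the construction if one of these bounds fails. Until then \eqref{eq:class} holds at all seeds, and $|\mathsf c_i(0)-x_i|\le Cs^{1/3}$.

Each index $i$ is given a deterministic target $J_i^*$, specified below. At step $l$, condition on $H_1,\dots,H_{l-1}$. For each surviving index let $\Lambda_i$ be a unit vector pointing from $J_i(\Phi_{l-1})$ to $J_i^*$, and let $\cL_i$ be the operator in \eqref{eq:linear} for $\Phi_{l-1}$. Divide the survivors into groups of size $\lceil e^{\vartheta N}\rceil$, discarding the remainder.

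By Lemma~\ref{lem:sep}, at least a fraction $1/p$ of the variables $\Lambda_i\cdot\cL_i(H_l)$ in a group can be chosen pairwise $\rho'/2\sqrt N$ apart in $L^2$. Sudakov's inequality, Gaussian concentration and a union bound show that, for each group, with probability at least $1-2e^{-c\vartheta N}$,
\[
\max_i\Lambda_i\cdot\cL_i(H_l)\ge c\sqrt\vartheta,\qquad\max_i|\cL_i(H_l)|\le C\sqrt\vartheta .
\]
By Markov's inequality, with probability at least $1-4e^{-c\vartheta N}$ this holds in at least half of the groups. From each such group keep the index that attains the first maximum.

A step divides the number of survivors by at most $8e^{\vartheta N}$, and $L\vartheta=c_0/2$. So some index $i$ survives all $L$ steps, with probability at least $1-\exp(-cs^{2/3}N)$. We have $\sqrt{s\vartheta/L}=\sqrt{sc_0/2}/L$, while the error in \eqref{eq:linear} is $O(s/L)$. Hence there are constants $c_2>0$ and $C_2\ge1$, independent of the targets, such that the increments $\xi_l=J_i(\Phi_l)-J_i(\Phi_{l-1})$ satisfy
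\[
\Lambda_i\cdot\xi_l\ge v,\qquad|\xi_l|\le C_2v,\qquad\text{where }v=c_2\sqrt s/L .
\]
The distance $\delta_l=|J_i(\Phi_l)-J_i^*|$ then obeys $\delta_l^2\le\delta_{l-1}^2-2v\delta_{l-1}+C_2^2v^2$. So $\delta_l\le\delta_{l-1}-v/2$ if $\delta_{l-1}\ge C_2^2v$, and $\delta_l\le2C_2^2v$ otherwise. It follows that
\begin{equation}\label{eq:approach}
\delta_L\le\max\big\{\delta_0-c_2\sqrt s/2,\ Cs^{7/6}\big\}.
\end{equation}

We now specify the targets. Let $J_i^*=(0,\nabla^2e_\Phi(0)+t_iI)$, where $t_i\in[0,c_2\sqrt s/4\sqrt r]$ is chosen so that all $r$ eigenvalues of this matrix have modulus at least $c\sqrt s$. Then $\delta_0\le s^{2/3}+c_2\sqrt s/4\le c_2\sqrt s/2$. By \eqref{eq:approach}, the function $e=e_{\Phi_L}$ at the surviving seed satisfies
\[
|\nabla e(0)|\le Cs^{7/6},\qquad\|(\nabla^2e(0))^{-1}\|\le Cs^{-1/2}.
\]
Its third derivatives are bounded. For small $s$, the map $u\mapsto u-(\nabla^2e(0))^{-1}\nabla e(u)$ is therefore a contraction of the ball of radius $s^{3/5}$. The fixed point gives a $q$-critical point of $\Phi_L$ within $Cs^{1/3}\le\rho$ of $x_i$.
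\end{proof}

\subsection{Proof of Proposition \ref{prop:exact}}
Take $a$, $\lambda$ and $c_0$ from Proposition~\ref{prop:approx}. Let $\gamma=(\lambda-2\sqrt{\nu''(q)})/4$ and $\rho=\sqrt d$. Take $r$ from Lemma~\ref{lem:hess} with $\eta=\gamma$, and $C_1$ from \eqref{eq:bound}. With $H'$ an independent copy of $H$, realize \eqref{eq:split} by
\[
H^0=\sqrt{1-s}\,H+\sqrt s\,H',\qquad H^1=\sqrt s\,H-\sqrt{1-s}\,H' ,
\]
and put $\Phi=\sqrt{1-s}\,H^0$. Call $m\in\Sp(a)$ \emph{good} if $H^0(m)\ge\Es(a)-(C_1+2)s$ and $\Phi$ has a family of seeds as in Lemma~\ref{lem:steer}, all within $\rho$ of $m$. This notion depends only on $H^0$. Let $\mathcal E$ be the event that every good point is within $4\rho$ of a $q$-critical point of $H$.

We first show that $\mathcal E$ holds w.o.p.\ when $s$ is small. Condition on $H^0$. By Lemma~\ref{lem:cover}, w.o.p.\ the good points are covered by $e^{CsN}$ balls of radius $\rho$. In each ball that contains a good point choose one, and apply Lemma~\ref{lem:steer} to its seeds and to $\Phi+\sqrt sH^1=H$. If all these applications succeed, then $\mathcal E$ holds. The probability that one of them fails is at most $\exp(CsN-cs^{2/3}N)$, which is exponentially small for small $s$.

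Next we show that a given deep point of $H$ is good with probability close to $1$. Take $\eps\le s$ from Proposition~\ref{prop:approx} with $\eps'=s$. Fix $H$ such that $\|H\|_5\le C_1$ and the conclusions of that proposition and of Lemma~\ref{lem:hess} hold. Fix $m\in\Deep_a(\eps)$ and its points $x_i$. Let $U_i$ be spanned by the top $r$ eigenvectors of $\nabla^2H(x_i)|_{x_i^\perp}$. By \eqref{eq:hess}, at $(x_i,U_i)$ the function $H$ has
\[
|\nabla f(0)|\le s,\qquad\nabla^2f(0)|_W\le-2\gamma,\qquad|\nabla e_H(0)|\le Cs .
\]
We have $\Phi-H=\sqrt sH'+O(s)$ in the norm $\|\cdot\|_5$. So the first two conditions for a seed hold for $\Phi$. By \eqref{eq:linear}, $\nabla e_\Phi(0)$ is $O(s)$ plus a centered Gaussian vector in $\R^r$ with covariance $O(1/N)$. Thus each $(x_i,U_i)$ is an $s$-seed of $\Phi$ with probability $1-o(1)$ over $H'$, uniformly in $i$. By Markov's inequality, at least half of them are seeds with probability $1-o(1)$. Since also $H'(m)\to0$ in probability, $m$ is good with probability $1-o(1)$.

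If this $H$ has some $m\in\Deep_a(\eps)$ with no $q$-critical point within $4\rho$, it follows that $\PP(\mathcal E^c\,|\,H)\ge1/2$. The set of such $H$ has probability at most $2\PP(\mathcal E^c)$. \qed

\section{The upper bound on the number of deep critical points}\label{sec:count}

We prove Part (1) of Theorem~\ref{thm:deep}. By scaling we may take $q=1$. Let $\rho$ be small; constants in this section do not depend on it. Use \eqref{eq:split} with $s=\rho^6$.

W.o.p.\ $H^0\ge\Es(1)-C\rho^3$ on $\Deep_1(\rho^3)$. So by Lemma~\ref{lem:cover}, $\Deep_1(\rho^3)$ is covered by $e^{C\rho N}$ balls of radius $\rho$ that are determined by $H^0$. Condition on $H^0$, and let $x$ be the center of one of these balls. On $\{y\in x^\perp:|y|\le\rho\}$ put
\[
f=\sqrt{1-s}\,H^0\circ\chi_x,\qquad h=H^1\circ\chi_x,\qquad A=\nabla^2f(0).
\]
Let $\Pi$ be the spectral projection of $A$ for $[-\sqrt\rho,\sqrt\rho]$, and let $k$ be its rank. By \eqref{eq:hess} and Lemma~\ref{lem:hess}, we may assume that $k\le C\sqrt\rho N$. The matrix $\tilde A=A+\Pi$ satisfies $\|\tilde A^{-1}\|\le\rho^{-1/2}$ and $\|\tilde A^{-1}A\|\le1$. So if $\|R\|\le C\rho$, then
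\begin{equation}\label{eq:det}
|\det(A+R)|\le e^{C\sqrt\rho N}|\det\tilde A|,\qquad|\det(\tilde A+R)|\ge e^{-C\sqrt\rho N}|\det\tilde A| .
\end{equation}

Let $\mathcal N$ be the number of critical points $y$ of $f+\sqrt sh$ at which $\|\nabla^2h(y)\|\le C$. On the event $\|H^1\|_5\le C$ this restriction excludes nothing. At these points the Hessian is $A+O(\rho)$. The covariance of $\sqrt s\nabla h(y)$ lies between $vI$ and $v'I$, where $v=s\nu'(1)/N$ and $v'=(1+2\rho^2)v$. The Kac--Rice formula \cite[Chapter 11]{AT} and \eqref{eq:det} give
\[
\E[\mathcal N\,|\,H^0]\le e^{C\sqrt\rho N}|\det\tilde A|\,(2\pi v)^{-(N-1)/2}\int_{|y|\le\rho}e^{-|\nabla f(y)|^2/2v'}dy .
\]
The map $\Theta(y)=\nabla f(y)+\Pi y$ has derivative $\tilde A+O(\rho)$, so it is injective on the ball. Moreover $|\nabla f|\ge|(I-\Pi)\Theta|$ and $|\Pi\Theta|\le C$. Change variables to $\Theta$ and use \eqref{eq:det} again. A ball of radius $C$ in $\R^k$ has volume at most $(C/k)^{k/2}$, so
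\[
\E[\mathcal N\,|\,H^0]\le e^{C\sqrt\rho N}\Big(\frac{CN}{ks}\Big)^{k/2}\le\exp\big(CN\sqrt\rho\log(1/\rho)\big),
\]
where the middle factor is $1$ if $k=0$. Sum over the balls and apply Markov's inequality. For small $\rho$ we get $|\Crit_1(\rho^3)|\le e^{\delta N}$ w.o.p. \qed

\section{Proofs of the main results: Theorems \ref{thm:support}, \ref{thm:states} and \ref{thm:deep}}

\subsection{Proof of Theorem \ref{thm:deep}, Part (2)}
By scaling, take $q=1$. Since $H$ is Lipschitz, it is enough to find a critical point within $16\delta$ of each deep point, for every small $\delta$.

We first realize the sphere as the outermost sphere of a model at positive temperature. Let $\varphi$ be the minimizer in (P2) for $q=1$. Since $g_\varphi'(1)=0$ and $g_\varphi\le g_\varphi(1)$, we have $g_\varphi''(1)\le0$, that is, $\varphi(1)\le\nu''(1)^{-1/2}$. For large $\beta$, extend $\varphi$ with slope $-\beta$ until it vanishes, at $\varrho=1+\varphi(1)/\beta$. Then $-\varphi'/\beta$ is a distribution function, and $\varphi<\nu''^{-1/2}$ on $(1,\varrho)$. Hence $g_\varphi<g_\varphi(1)$ on $(1,\varrho)$.

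For the mixture $\nu(\varrho t)$ and the function $\varphi(\varrho t)/\varrho$, the function in (P1) is $g_\varphi(\varrho t)$. So $\varphi(\varrho t)/\varrho$ is the function $\varphi_\beta$ of this mixture, and $\qs=1/\varrho$. Its Hamiltonian on $\Sp(\qs)$ is the original one on $\Sp$, with distances divided by $\sqrt\varrho\le2$. We may therefore assume that $q=\qs\ge1-\delta^2$, and look for a critical point within $8\delta$.

If $\qs$ is isolated in $S$, apply Proposition~\ref{prop:isolated}. Otherwise, by Lemma~\ref{lem:var}(2), Proposition~\ref{prop:exact} applies. Take $d\le\delta^2$ and $a=\qs-d\in S$, and let $\eps_1\le\delta^2$ be given by that proposition. By Proposition~\ref{prop:bands}, the bands $\Band(m_0,\eps_1)$ with $m_0\in\Deep_a(\eps_1)$ miss a mass of at most $e^{-cN}$. By \eqref{eq:heavy}, for small $\eps$ and every $m\in\Deep_{\qs}(\eps)$, the set $\Band(m,\eps_1)$ has larger mass. So it shares a point $\sigma$ with one of these bands. Then
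\[
|\sigma-m|^2\le1-\qs+2\eps_1\le4\delta^2,\qquad|\sigma-m_0|^2\le1-a+2\eps_1\le4\delta^2 .
\]
There is a $\qs$-critical point within $4\delta$ of $m_0$, and it is within $8\delta$ of $m$. \qed

\subsection{Proof of Theorem \ref{thm:support}}
Fix $\eps>0$. By Theorem~\ref{thm:deep}(2) there is $\eps_1\le\eps/2$ such that w.o.p.\ every $m\in\Deep_q(\eps_1)$ is within $\eps/2$ of some $m'\in\Crit_q(\eps)$. In that case $\Band(m,\eps_1)\subset\Band(m',\eps)$. The last assertion of the theorem now follows from Proposition~\ref{prop:bands}.

A diagonal argument gives Part (2) for a slowly decreasing sequence $\eps_N$. In particular, $\Crit_\star$ is nonempty with probability tending to $1$. Part (1) then follows from Theorem~\ref{thm:deep}(1). \qed

\subsection{Proof of Theorem \ref{thm:states}}
Apply Lemma~\ref{lem:deloc} at both temperatures, with $\delta/4$ in place of $\delta$, to get common values of $\eta$ and $c$. Let $\rho=\min(\eta/2,\delta/4)$. By Lemma~\ref{lem:cover} we can choose $\eps\le\eta/2$ so that w.o.p.\ each of $\Deep_{\qs}(\eps)$ and $\Deep_{\qs'}(\eps)$ is covered by $e^{cN/4}$ balls of radius $\rho$, centered on the respective sphere.

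On the event in the theorem, there are centers $y,y'$ of two such balls with $\sigma\in\Band(y,\eta)$, $\sigma'\in\Band(y',\eta)$ and $|\sigma\cdot\sigma'-y\cdot y'|>\delta/2$. By \eqref{eq:identity} and Lemma~\ref{lem:deloc}, for each pair $(y,y')$ this has $G_\beta\otimes G_{\beta'}$-mass at most $2e^{-cN}$. There are at most $e^{cN/2}$ pairs. \qed

\appendix
\section{Auxiliary results}

The Gaussian inequalities used here and above can be found in \cite{AT,LT}.

\begin{lem}[Covering the deep points]\label{lem:cover}
There is $C=C(\nu,q)$ such that, for all $\eps,\rho\in(0,1)$, w.o.p.\ $\Deep_q(\eps)$ is covered by $\exp(CN\eps/\rho^2)$ balls of radius $\rho$ centered on $\Sp(q)$.
\end{lem}

\begin{proof}
Let $\mathcal T\subset\Deep_q(\eps)$ be maximal subject to $|x\pm y|\ge\rho$ for distinct $x,y\in\mathcal T$. For such points, $\nu(q)-\nu(x\cdot y)\ge c\rho^2$. Let $H'$ be an independent copy of $H$, with expectation $\E'$. By Sudakov's inequality,
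\[
\E'\max_{\Sp(q)}(H+\sqrt\eps H')\ge\Es(q)-\eps+c\rho\sqrt{\eps N^{-1}\log|\mathcal T|}.
\]
The left side concentrates around $\sqrt{1+\eps}\,\Es(q)$, so w.o.p.\ it is at most $\Es(q)+C\eps$. This bounds $|\mathcal T|$, and the balls around the points of $\pm\mathcal T$ form the cover.
\end{proof}

For $f(x)=\sum_p\gamma_p\langle f_p,x^{\otimes p}\rangle$ with symmetric tensors $f_p$, where the sum is over $p$ with $\gamma_p>0$, let $\|f\|_\nu^2=\sum_p|f_p|^2$. This is $1/N$ times the squared Cameron--Martin norm. If $\ell$ is a deterministic finite linear combination of derivatives at given points, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CM}
|\ell(f)|\le\|f\|_\nu\,\big(N\Var\ell(H)\big)^{1/2}.
\end{equation}

\begin{lem}[From one point to many]\label{lem:transfer}
For every $C_0$ there is $K_0$ with the following property. Let $\mathcal A_i$, $i\le e^{C_0N}$, be sets of functions with $\PP(H\in\mathcal A_i)\ge e^{-N}$. With probability at least $1-e^{-N}$, for every $i$ we can write $H=\tilde H+f$ with $\tilde H\in\mathcal A_i$ and $\|f\|_\nu\le K_0$.
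\end{lem}

\begin{proof}
By the Gaussian isoperimetric inequality, this fails for a given $i$ with probability at most $\exp(-N(K_0-\sqrt2)^2/2)$. Take a union bound.
\end{proof}

\begin{lem}[Hessians at all points]\label{lem:hess}
There is $C=C(\nu,q)$, and for every $\eta>0$ an integer $r$, such that w.o.p.\ the following holds for all $x\in\Sp(q)$. The matrix $\nabla^2H(x)|_{x^\perp}$ has at most $r$ eigenvalues above $2\sqrt{\nu''(q)}+\eta$, and at most $C\eta N$ eigenvalues in any interval of length $\eta$.
\end{lem}

\begin{proof}
For fixed $x$ this is a GOE matrix with limiting edge $2\sqrt{\nu''(q)}$. With probability tending to $1$, it has no eigenvalue above $2\sqrt{\nu''(q)}+\eta/4$, and at most $C\eta N$ eigenvalues in any interval of length $2\eta$. Apply Lemma~\ref{lem:transfer} to these events on a net of mesh $c\eta$. By \eqref{eq:CM}, $\nabla^2f(x)|_{x^\perp}$ has Hilbert--Schmidt norm at most $CK_0$. It is therefore the sum of a matrix of rank at most $CK_0^2/\eta^2$ and a matrix of norm at most $\eta/4$. By \eqref{eq:bound}, passing to a nearby point moves each eigenvalue by at most $\eta/4$. Weyl's inequalities complete the proof.
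\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} R.~J. Adler and J.~E. Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

\bibitem{BS} D.~Belius and M.~A. Schmidt, Complexity of local maxima of given radial derivative for mixed $p$-spin Hamiltonians, arXiv:2207.14361.

\bibitem{BSZ} G.~Ben Arous, E.~Subag and O.~Zeitouni, Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime, \emph{Comm. Pure Appl. Math.} 73 (2020). Numbering as in arXiv:1804.10573.

\bibitem{Bl} D.~Blackwell, An analog of the minimax theorem for vector payoffs, \emph{Pacific J. Math.} 6 (1956).

\bibitem{Ch} W.-K. Chen, The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models, \emph{Electron. J. Probab.} 18 (2013).

\bibitem{CS} W.-K. Chen and A.~Sen, Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models, \emph{Comm. Math. Phys.} 350 (2017).

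\bibitem{DS} A.~Dembo and E.~Subag, Disordered Gibbs measures and Gaussian conditioning, arXiv:2409.19453.

\bibitem{Gu} F.~Guerra, Broken replica symmetry bounds in the mean field spin glass model, \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{HS} B.~Huang and M.~Sellke, A constructive proof of the spherical Parisi formula, arXiv:2311.15495.

\bibitem{JT} A.~Jagannath and I.~Tobasco, Bounds on the complexity of replica symmetry breaking for spherical spin glasses, \emph{Proc. Amer. Math. Soc.} 146 (2018).

\bibitem{LT} M.~Ledoux and M.~Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{Pa1} D.~Panchenko, A note on Talagrand's positivity principle, \emph{Electron. Commun. Probab.} 12 (2007).

\bibitem{Pa2} D.~Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer, 2013.

\bibitem{Pa3} D.~Panchenko, Free energy in the mixed $p$-spin models with vector spins, \emph{Ann. Probab.} 46 (2018).

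\bibitem{PT} D.~Panchenko and M.~Talagrand, On the overlap in the multiple spherical SK models, \emph{Ann. Probab.} 35 (2007).

\bibitem{Se} M.~Sellke, On marginal stability in low temperature spherical spin glasses, arXiv:2409.15728.

\bibitem{Su1} E.~Subag, The geometry of the Gibbs measure of pure spherical spin glasses, \emph{Invent. Math.} 210 (2017).

\bibitem{Su2} E.~Subag, Free energy landscapes in spherical spin glasses, \emph{Duke Math. J.} 173 (2024). Numbering as in arXiv:1804.10576.

\bibitem{Su3} E.~Subag, Geometry of spherical spin glasses, arXiv:2601.15966.

\bibitem{Ta} M.~Talagrand, Free energy of the spherical mean field model, \emph{Probab. Theory Related Fields} 134 (2006).

\end{thebibliography}

\end{document}
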